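\documentclass[12pt,a4paper]{article}
\usepackage{a4wide,amsmath,amssymb}
\usepackage[T1]{fontenc}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defi}[thm]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\fin}{\hfill$\Box$\medskip}

\begin{document}

\begin{center}
{\Large\bf Wegner and Minami estimates in the presence of atoms}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

{\small\noindent{\bf Abstract}: Let $H=\Delta+V$ be the Anderson model on $\Z^d$, with a bounded i.i.d. potential of law $\mu$. The classical estimates of Wegner and Minami control the number of eigenvalues in a short interval, but they lose their content when $\mu$ has an atom. We prove that for $d\geq2$ they hold at all energies, up to an exponentially small finite-size term, whenever $\mu$ has an absolutely continuous component. The mass of this component may be arbitrarily small and the rest of $\mu$ is arbitrary. In particular, the density of states is bounded, which is false for $d=1$. For laws with atoms in dimension $d\geq 2$, the best general result seems to have been the log-H\"older continuity proved by Craig and Simon in 1983. The proof starts from the splitting argument by which Nourdin and Poly extended Prohorov's theorem to polynomials.}

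\section{Introduction and main results}

Let $(V_x)_{x\in\Z^d}$ be independent copies of a bounded random variable with law $\mu$. The Anderson model is the operator on $\ell^2(\Z^d)$ given by
\[
H=\Delta+V,\qquad (\Delta\psi)(x)=\sum_{y\sim x}\psi(y),
\]
the sum running over the nearest neighbours of $x$. A cube of side $L$ is a translate $\Lambda$ of $\{1,\ldots,L\}^d$. We write $H_\Lambda=\Delta_\Lambda+V$ for the compression of $H$ to $\ell^2(\Lambda)$, and $\cN_\Lambda(I)$ for the number of its eigenvalues in $I$, counted with multiplicity. As $L\to\infty$, the measures $|\Lambda|^{-1}\E\,\cN_\Lambda$ converge weakly to a probability measure $\nu$, the density of states measure (see \cite{Kirsch}).

How regular is $\nu$, and how likely is it that several eigenvalues fall in the same short interval? The classical answer involves the concentration function
\[
Q_\mu(t)=\sup_{a\in\R}\mu([a,a+t]).
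\]
Below, $k^{\underline n}=k(k-1)\cdots(k-n+1)$ and $k^{\underline 0}=1$.

\begin{thm}[Wegner; Minami; Combes, Germinet, Klein]\label{classical}
There is an absolute constant $C$ such that, for every $n\geq1$, every cube $\Lambda$ and every bounded interval $I$,
\begin{equation}\label{eq-classical}
\E\big[\cN_\Lambda(I)^{\underline n}\big]\leq \big(C\,|\Lambda|\,Q_\mu(|I|)\big)^n .
\end{equation}
\end{thm}

For $\mu$ with a bounded density, the case $n=1$ is due to Wegner \cite{Wegner} and shows that $\nu$ has a bounded density. The case $n=2$ is due to Minami \cite{Minami}, and the higher orders to \cite{BHS,GV}. For general $\mu$, see \cite{CHK,CGK}. These bounds are basic inputs in the usual proofs of localization and of Poisson statistics.

What is left of (\ref{eq-classical}) when $\mu$ has an atom? Then $Q_\mu(t)$ does not tend to zero with $t$, and Theorem \ref{classical} gives no regularity at all. This already happens for a crystal with impurities at concentration $p<1$, say
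\begin{equation}\label{diluted}
\mu=(1-p)\,\delta_0+p\,\mathcal{U}_{[0,1]},
\end{equation}
where $\mathcal U_{[0,1]}$ is the uniform law.

The lack of a Wegner estimate for laws with atoms is an old difficulty, and a good deal of work has gone into getting around it. Craig and Simon \cite{CS} proved that $\nu(I)\leq C/\log(1/|I|)$ for short intervals, for every bounded ergodic potential. In dimension one, transfer matrices yield H\"older continuity \cite{LePage} and localization \cite{CKM}. In higher dimensions, Bourgain and Kenig \cite{BK} treated Bernoulli potentials on $\R^d$ by proving a weak substitute for Wegner's estimate along a multiscale induction. Their scheme led to localization near the spectral edge on $\Z^2$ (Ding and Smart \cite{DS}), on $\Z^3$ (Li and Zhang \cite{LZ}) and, very recently, on $\Z^d$ for all $d\geq2$ (Li, Liu and Zhang \cite{LLZ}). Imbrie \cite{Imbrie} obtained log-H\"older continuity of high order, and logarithmic level spacing bounds, for weak hopping and a potential taking many values. Finally, Rojas-Molina \cite{RM} and Elgart and Klein \cite{EK} proved Wegner estimates near the bottom of the spectrum when a regular random potential lives on a fixed, relatively dense set of sites.

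For $d\geq2$, each of these results either gives a logarithmic modulus or is confined to a special range of energies. To the best of our knowledge, even the H\"older continuity of $E\mapsto\nu((-\infty,E])$ on the whole line was open for every non-degenerate law with an atom, including (\ref{diluted}). We shall see that for (\ref{diluted}) this function is Lipschitz.

Our guide is an analogy with the central limit theorem. By a theorem of Prohorov \cite{Prohorov}, an absolutely continuous component is enough for convergence in total variation, whatever the rest of the law may be. Nourdin and Poly \cite{NP} showed that this remains true for multilinear polynomials with small influences. This suggests measuring the regularity of $\mu$ by that of its best part.

\begin{defi}
Let $p\in(0,1]$. A probability measure $\lambda$ is a {\bf component of weight $p$} of $\mu$ if $\mu\geq p\lambda$. We say that $\mu$ has an {\bf absolutely continuous component} if it is not singular with respect to Lebesgue measure.
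\end{defi}

The variables need not be identically distributed. In particular, a bounded deterministic background may be added to the potential.

\begin{defi}
Let $p\in(0,1]$, $M>0$, and let $Q:(0,\infty)\to(0,\infty)$ be nondecreasing. A potential $V$ belongs to $\mathcal{D}(p,M,Q)$ if the $V_x$ are independent, $|V_x|\leq M$, and the law of each $V_x$ has a component $\lambda_x$ of weight $p$ with $Q_{\lambda_x}\leq Q$.
\end{defi}

Here is our main result.

\begin{thm}\label{main}
Let $d\geq2$ and $V\in\mathcal{D}(p,M,Q)$.
\begin{itemize}
\item[(a)] For every $n\geq1$, every cube $\Lambda$ of side $L$ and every bounded interval $I$ of positive length,
\begin{equation}\label{eq-main}
\E\big[\cN_\Lambda(I)^{\underline n}\big]\leq C_n\,|\Lambda|^n\big(Q(|I|)^n+e^{-cL}\big),
\end{equation}
where $C_n$ depends only on $d,p,M,n$, and $c>0$ only on $d,p$.
\item[(b)] If $Q(t)\leq\rho t$ for some $\rho$ and all $t>0$, then for every $s\in(0,1)$,
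\[
\sup_{x,y\in\Z^d}\ \sup_{z\in\C\setminus\R}\ \E\big|\langle\delta_x,(H-z)^{-1}\delta_y\rangle\big|^s<\infty .
\]
\end{itemize}
\end{thm}

Part (b) extends the a priori bound of Aizenman and Molchanov \cite{AM} to potentials with atoms. Part (a) has the following consequence.

\begin{cor}\label{cor-dos}
Let $d\geq2$ and let $\mu$ be compactly supported. For every component $\lambda$ of $\mu$, there is a constant $C$ such that $\nu(I)\leq C\,Q_\lambda(|I|)$ for all bounded intervals $I$ of positive length. In particular, if $\mu$ has an absolutely continuous component, then $\nu$ has a bounded density.
\end{cor}

There is no restriction on the energy, on the strength of the disorder or on the size of the atoms. On the other hand, every component of a purely atomic law has atoms, so our results give no regularity in that case. The Bernoulli model is not settled here.

The next statement shows that the assumption $d\geq2$ is needed, and that the term $e^{-cL}$ has the right order in the plane. Its first part is Halperin's argument, see \cite{ST}.

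\begin{prop}\label{sharp}
(a) Let $d=1$, $\mu(\{0\})\geq\frac12$ and $\mu(\{4\})>0$. Then $\nu$ does not have a bounded density, whatever the rest of $\mu$.

(b) Let $d=2$ and $a\in\R$. For every cube of side $L$, $\E\,\cN_\Lambda(\{a\})\geq\mu(\{a\})^L$.
\end{prop}

Let us explain the method. Nourdin and Poly write each variable as $\varepsilon U+(1-\varepsilon)W$, with $\varepsilon$ Bernoulli and $U$ regular. They freeze all the $\varepsilon$'s and $W$'s, check that the resulting function of the $U$'s is non-degenerate with high probability, and then integrate by parts in the $U$'s. We split and freeze in the same way, and use spectral averaging in place of integration by parts. Non-degeneracy now means that no eigenfunction can hide from the random set $S=\{x:\varepsilon_x=1\}$. The randomness of $S$ matters: the generalized eigenfunction $\sin(\pi x_1/2)$ of $\Delta$ vanishes on $2\Z^d$.

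We first show that, outside small clusters, any function is controlled by its values on $S$ and by its error in the eigenvalue equation. Clusters of size $n$ have exponentially small probability. Solving the equation inside such a cluster in the obvious way costs a factor $C^n$, which is too much. The dimension enters through the following deterministic inequality, which reduces this cost to $e^{o(n)}$.

\begin{prop}\label{subexp}
Let $d\geq2$ and $m,\delta>0$. There is a constant $C=C(d,m,\delta)$ such that, for every $q:\Z^d\to\C$ with $|q|\leq m$ and every finitely supported $\psi:\Z^d\to\C$,
\[
\|\psi\|_\infty\leq C\,e^{\delta\,|{\rm supp}\,\psi|}\,\|(\Delta+q)\psi\|_\infty .
\]
\end{prop}

Several other ideas are borrowed. Deducing a Wegner estimate from spectral averaging and a lower bound on the mass of eigenfunctions is the strategy of \cite{CHK}, and the resampling in Step 5 comes from \cite{CGK}. Solving the equation layer by layer goes back at least to \cite{CS} and underlies the cone arguments of \cite{Imbrie,LZ}. The special role of the diagonals of $\Z^2$ was exploited in \cite{BLMS,DS}. Proposition \ref{subexp} is a relative of the lower bounds on the support of solutions in \cite{LZ,Krymskii,Wang}; note that in the plane a solution with infinite support may live on a single line. Step 2 is a randomized form of the observability recursion of linear control theory, and an adaptive revealing of the disorder is also central in \cite{LLZ}.

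Section 2 contains the proofs of Corollary \ref{cor-dos} and of Propositions \ref{sharp} and \ref{subexp}. Theorem \ref{main} is proved in Section 3.

\section{Proofs of the results other than Theorem \ref{main}}

\subsection{Two lemmas}

The first lemma is the standard spectral averaging bound. We write $\Pi_y$ for the orthogonal projection on $\delta_y$.

\begin{lemma}\label{averaging}
Let $\Lambda$ be finite, $A$ self-adjoint on $\ell^2(\Lambda)$, $y\in\Lambda$, and $\lambda$ a probability measure. For every interval $I$ of length $\eta\in(0,\infty)$,
\[
\int\langle\delta_y,\1_I(A+u\Pi_y)\delta_y\rangle\,\lambda(du)\leq11\,Q_\lambda(\eta).
\]
\end{lemma}
{\it Proof}. Let $E$ be the centre of $I$ and $z=E+i\eta$, so that $\1_I(t)\leq2\eta\,{\rm Im}\,(t-z)^{-1}$. Put $g=\langle\delta_y,(A-z)^{-1}\delta_y\rangle$ and write $-1/g=a+ib$. Since ${\rm Im}\,g=\eta\|(A-z)^{-1}\delta_y\|^2\geq\eta|g|^2$, we have $b\geq\eta$. By the resolvent identity,
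\[
{\rm Im}\,\langle\delta_y,(A+u\Pi_y-z)^{-1}\delta_y\rangle={\rm Im}\,\frac1{u+1/g}=\frac{b}{(u-a)^2+b^2}.
\]
Cover $\R$ by the intervals $a+[k\eta,(k+1)\eta]$, $k\in\Z$. The $\lambda$-integral of the right-hand side is at most
\[
2Q_\lambda(\eta)\sum_{k\geq0}\frac b{k^2\eta^2+b^2}\leq2Q_\lambda(\eta)\Big(\frac1b+\frac\pi{2\eta}\Big)\leq\frac{2+\pi}\eta\,Q_\lambda(\eta).
\]
It remains to multiply by $2\eta$.\fin

The second lemma says that a set with gaps at many scales has many points.

\begin{lemma}\label{scales}
Let $0<a_i\leq b_i$ for $i\geq1$, with $a_{i+1}\geq4b_i$. For a finite set $Y\subset\R$, the number of indices $i$ such that two points of $Y$ are at a distance in $[a_i,b_i]$ is at most $|Y|$.
\end{lemma}
{\it Proof}. Let $n(t)$ be the largest size of a subset of $Y$ whose mutual distances are all at least $t$. Suppose that $y,y'\in Y$ and $|y-y'|\in[a_i,b_i]$, and let $X$ realize $n(4b_i)$. At most one point of $X$ is at distance less than $b_i$ from $\{y,y'\}$. Remove it, if there is one, and add $y$ and $y'$. This shows that $n(a_i)\geq n(4b_i)+1\geq n(a_{i+1})+1$. Since $i\mapsto n(a_i)$ is nonincreasing and takes values in $[0,|Y|]$, the claim follows.\fin

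\subsection{Proof of Corollary \ref{cor-dos}}

Apply (\ref{eq-main}) with $n=1$ and $Q=Q_\lambda$. For an open interval $I$, weak convergence gives
\[
\nu(I)\leq\liminf_{L\to\infty}|\Lambda|^{-1}\E\,\cN_\Lambda(I)\leq C_1Q_\lambda(|I|).
\]
Any interval of positive length lies in an open interval twice as long, and $Q_\lambda(2t)\leq2Q_\lambda(t)$. This proves the first assertion.

Suppose now that $\mu\geq g(t)dt$ with $g\geq0$ and $\int g>0$. Put $p=\int\min(g,1)$ and $\lambda=p^{-1}\min(g(t),1)dt$. Then $\lambda$ is a component of weight $p$ with $Q_\lambda(t)\leq t/p$, so $\nu$ has a bounded density.\fin

\subsection{Proof of Proposition \ref{sharp}}

(a) Let $\tau=\sqrt5-2<\frac14$ and $E=\tau+\tau^{-1}$. The function $x\mapsto\tau^{|x|}$ is an eigenfunction of $\Delta+4\Pi_0$ with eigenvalue $E$. Let $\varphi$ be its restriction to $[-\ell,\ell]$. If $V_0=4$ and $V_x=0$ for $0<|x|\leq\ell$, then $(H-E)\varphi$ is supported in $[-\ell-1,\ell+1]$ and has norm at most $2\tau^\ell\|\varphi\|$. This pattern has probability at least $\mu(\{4\})4^{-\ell}$.

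Cut $\Lambda$ into segments of $2\ell+3$ sites. The translates of $\varphi$ attached to the segments showing the pattern span a space on which $\|(H_\Lambda-E)\psi\|\leq2\tau^\ell\|\psi\|$. So $H_\Lambda$ has at least one eigenvalue in $I_\ell=[E-2\tau^\ell,E+2\tau^\ell]$ for each such segment. Since $I_\ell$ is closed, we obtain $\nu(I_\ell)\geq\mu(\{4\})4^{-\ell}/(2\ell+3)$. Hence $\nu(I_\ell)/|I_\ell|\to\infty$.

(b) On $\{1,\ldots,L\}^2$, the function $\psi(x)=(-1)^{x_1}\1_{\{x_1=x_2\}}$ satisfies $\Delta_\Lambda\psi=0$. It is therefore an eigenfunction with eigenvalue $a$ when $V=a$ on the diagonal.\fin

\subsection{Proof of Proposition \ref{subexp}}

We may assume $\delta\leq1$. Let $\psi\neq0$, $n=|{\rm supp}\,\psi|$ and $K=\log\|\psi\|_\infty$. By homogeneity, it suffices to show that the conditions
\begin{equation}\label{hyp}
\|(\Delta+q)\psi\|_\infty\leq1,\qquad K\geq\delta n
\end{equation}
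force $K$ to be bounded in terms of $d,m,\delta$. Set
\[
b=m+2d,\qquad\kappa=\frac\delta{16},\qquad\Gamma=\log\frac{8b}\kappa,\qquad\theta=\frac\kappa{2\Gamma+4}.
\]
We assume (\ref{hyp}) and $K\geq 8\Gamma$. The idea is that a function which decays exponentially must branch at every scale, and that each scale adds a fixed multiple of $K$ points to its support.

Translate so that $|\psi(0)|=e^K$. One of the $n$ slabs $\{x:x_1\in\{2j-1,2j\}\}$, $1\leq j\leq n$, misses the support. Replacing $\psi$ by $0$ to the right of this slab does not increase $\|(\Delta+q)\psi\|_\infty$. So we may assume that $\psi(x)=0$ for $x_1>2n$, the support having at most $n$ points.

\medskip
{\it Paths}. For $z\in\Z^2$, let $u(z)=\max_{w\in\Z^{d-2}}|\psi(z,w)|$. Let $e,f\in\{\pm e_1,\pm e_2\}$ be orthogonal. The bound on $(\Delta+q)\psi$ at the points $(z+e,w)$ gives
\begin{equation}\label{cone}
u(z)\leq1+u(z+e+f)+b\max\{u(z+e-f),\,u(z+e),\,u(z+2e)\}.
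\end{equation}
It is essential that the coefficient of $u(z+e+f)$ is exactly one. If $\log u(z)\geq\Gamma$, then $1\leq\kappa u(z)/8$. Since $e^{-\kappa/2}\leq1-\kappa/4$, inequality (\ref{cone}) allows at least one of the following moves from $z$:
\begin{itemize}
\item a {\it cheap} step to $z+e+f$, along which $\log u$ decreases by at most $\kappa/2$;
\item a {\it costly} step to $z+e-f$, $z+e$ or $z+2e$, along which $\log u$ decreases by at most $\Gamma$.
\end{itemize}
A succession of such steps is called an $(e,f)$-path. If $\log u(z)\geq k\Gamma$, there is an $(e,f)$-path of $k$ steps starting at $z$, and it stays in the support of $u$. Each step advances by $1$ or $2$ in the direction $e$, and by at most $1$ in the directions $\pm f$.

\medskip
{\it Ridge points}. For $k\geq0$, put $h(k)=\kappa k+\max_{z_2}\log u(k,z_2)$. Let $k_0$ be the first maximizer of $h$ on $\{k\geq0\}$, and $k_{i+1}$ its first maximizer on $\{k>k_i\}$. We have $h(k_0)\geq K$. Whenever $h(k_i)$ is finite, $\kappa k_i\leq2\kappa n\leq K/8$.

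If $h(k_i)\geq3K/4$, the maximum of $\log u$ on the column $\{z_1=k_i\}$ is therefore at least $K/2\geq\Gamma$. One step of an $(e_1,e_2)$-path from a maximizer then shows that $h(k_{i+1})\geq h(k_i)-\Gamma$. By induction, $h(k_i)\geq K-i\Gamma\geq3K/4$ for all $i\leq K/(4\Gamma)$. Choosing a maximizer of $u$ in each of these columns, we obtain at least $K/(4\Gamma)$ points $y$, in distinct columns, such that
\begin{equation}\label{ridge}
\log u(y)\geq\frac K2,\qquad\log u(z)\leq\log u(y)-\kappa(z_1-y_1)\quad\mbox{whenever }z_1\geq y_1 .
\end{equation}
We call them ridge points.

\medskip
{\it Branching}. Fix an integer $r$ with $32/\theta\leq r\leq K/(8\Gamma)$ and a ridge point $y$. Since $\log u(y)\geq4r\Gamma$, we can make $4r$ successive steps from $y$, in directions of our choice.

Follow an $(e_2,e_1)$-path for $r$ steps, up to a point $y^+$, and let $j$ be the number of costly steps. We claim that $j\geq\theta r$. This is clear if $j>r/2$. Otherwise $y_1^+-y_1\geq r-2j\geq0$, and (\ref{ridge}) gives $\kappa(r-2j)\leq\kappa r/2+\Gamma j$, which proves the claim. No step decreases $z_2+z_1$ or $z_2-z_1$, and each costly step increases $z_2-z_1$ by at least one. Thus $v=y^+-y$ satisfies
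\[
v_2-v_1\geq\theta r,\qquad v_2+v_1\geq0 .
\]
In the same way, $r$ steps of a $(-e_2,e_1)$-path lead to a point $y^-$ such that $v'=y^--y$ satisfies
\[
-v'_2-v'_1\geq\theta r,\qquad-v'_2+v'_1\geq0 .
\]
Combining these inequalities, we get
\begin{equation}\label{fork}
|y_1^+-y_1^-|+\theta r\leq y_2^+-y_2^-\leq4r,\qquad|y_1^\pm-y_1|\leq r .
\end{equation}

Now follow $(e_1,e_2)$-paths of $3r$ steps from $y^+$ and from $y^-$. Let $k^*=\max(y_1^+,y_1^-)$, and consider the strips $\Sigma_l=\{z:z_1\in\{2l,2l+1\}\}$ with
\begin{equation}\label{strips}
k^*\leq2l,\qquad2l+1\leq k^*+\theta r/4 .
\end{equation}
There are at least $\theta r/8-2\geq\theta r/16$ of them, all contained in $\{y_1-r\leq z_1\leq y_1+2r\}$. The two paths meet each such strip, say at $z^+$ and $z^-$, and
\[
|z_2^+-y_2^+|+|z_2^--y_2^-|\leq(z_1^+-y_1^+)+(z_1^--y_1^-)\leq|y_1^+-y_1^-|+\theta r/2 .
\]
By (\ref{fork}), it follows that $\theta r/2\leq z_2^+-z_2^-\leq7r$. In other words, the set
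\[
Y_l=\{z_2:\ z\in\Sigma_l,\ u(z)>0\}
\]
contains two points at a distance in $[\theta r/2,7r]$.

\medskip
{\it Counting}. Order the ridge points by their first coordinate and keep one in every $4r$. This leaves at least $K/(16\Gamma r)$ points, whose families of strips (\ref{strips}) are disjoint. So, for every admissible $r$, there are at least $\theta K/(256\Gamma)$ values of $l$ such that $Y_l$ contains two points at a distance in $[\theta r/2,7r]$.

Let $B=\lceil56/\theta\rceil$, and let $i_0\geq1$ be an integer with $B^{i_0}\leq K/(8\Gamma)$. The scales $r=B,B^2,\ldots,B^{i_0}$ are admissible, and Lemma \ref{scales} applies with $a_i=\theta B^i/2$ and $b_i=7B^i$. Summing over $l$, we find
\[
\frac K\delta\geq n\geq\sum_l|Y_l|\geq i_0\,\frac{\theta K}{256\,\Gamma}.
\]
Hence $i_0\leq256\Gamma/(\theta\delta)$. Consequently $K<8\Gamma B^{1+256\Gamma/(\theta\delta)}$, as required.\fin

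\section{Proof of Theorem \ref{main}}

We proceed in seven steps. Distances in $\Z^d$ are taken in the sup norm. The letter $C$ denotes constants that depend only on $d,p,M$ and on their subscripts.

\medskip
{\bf Step 1: Splitting}. Let $\mu_x$ be the law of $V_x$. We may assume that
\[
V_x=\varepsilon_xU_x+(1-\varepsilon_x)W_x,
\]
where all the variables on the right are independent, $\varepsilon_x$ is Bernoulli with parameter $p$, $U_x$ has law $\lambda_x$, and $W_x$ has law $(\mu_x-p\lambda_x)/(1-p)$. If $p=1$ we take $W_x=0$. In all cases $|U_x|,|W_x|\leq M$.

Fix $\Lambda=\{1,\ldots,L\}^d$ and $z\in\C$ with $|z|\leq M+2d+1$. Set
\[
S=\{x\in\Lambda:\varepsilon_x=1\},\qquad q=W-z,\qquad D=\Delta_\Lambda+q .
\]
Then $|q|\leq m:=2M+2d+1$. Functions on $\Lambda$ are extended by zero. For $\psi:\Lambda\to\C$, $x\in\Lambda$ and $r\geq0$, define
\[
[\psi]_{x,r}=\max_{y\in\Lambda,\ |y-x|\leq r}\big(|D\psi(y)|+\1_S(y)|\psi(y)|\big).
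\]
Since $D$ and $H_\Lambda-z$ differ by the potential $\1_S(W-U)$, we have
\begin{equation}\label{residual}
[\psi]_{x,r}\leq(2M+1)\max_{y\in\Lambda,\ |y-x|\leq r}\big(|(H_\Lambda-z)\psi(y)|+\1_S(y)|\psi(y)|\big).
\end{equation}

{\bf Convention}. In Steps 2 to 4 we condition on $W$. Thus $q$ is deterministic, only $S$ is random, and all bounds are uniform in $q$. None of the events and random variables defined in these steps depends on $U$.

\medskip
{\bf Step 2: Control at a typical site}. Let $J\geq1$, $R=2J+1$ and $L\geq2R$. We show that for each $x\in\Lambda$ there is an event $\mathcal G_x$, determined by the part of $S$ within distance $R$ of $x$, such that
\begin{equation}\label{probG}
\PP(\mathcal G_x^c)\leq2(2R+1)^{d-1}(1-p/2)^J
\end{equation}
and, on $\mathcal G_x$,
\begin{equation}\label{local}
|\psi(x)|\leq C_R\,[\psi]_{x,R}\qquad\mbox{for all }\psi:\Lambda\to\C .
\end{equation}

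One of the points $x\pm Re_1$ lies in $\Lambda$, and by symmetry we assume that $x-Re_1$ does. Consider the layers
\[
Z_k=\{y\in\Lambda:\ y_1=x_1-R+k,\ \ |y_i-x_i|\leq R-k\mbox{ for }i\geq2\},\qquad0\leq k\leq R .
\]
They form a pyramid with apex $Z_R=\{x\}$. If $y\in Z_k$ with $k\geq2$, and $y'=y-e_1$, then
\[
\psi(y)=D\psi(y')-q(y')\psi(y')-\psi(y'-e_1)-\sum_{i=2}^d\big(\psi(y'+e_i)+\psi(y'-e_i)\big).
\]
Every site on the right belongs to $Z_{k-1}\cup Z_{k-2}$ or lies outside $\Lambda$. For $0\leq j\leq J$, let $v_j$ be the restriction of $\psi$ to $Z_{2j}\cup Z_{2j+1}$. Using the last formula twice, we obtain
\begin{equation}\label{transfer}
v_{j+1}=T_jv_j+g_j,\qquad\|T_j\|\leq C_R,\qquad\|g_j\|\leq C_R[\psi]_{x,R},
\end{equation}
where the linear maps $T_j$ are deterministic. Let $P_j$ be multiplication by $\1_S$ on $\ell^2(Z_{2j}\cup Z_{2j+1})$. These projections are independent, $\E P_j=p\,{\rm Id}$, and $\|P_jv_j\|\leq C_R[\psi]_{x,R}$.

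We define random subspaces $F_j\subset\ell^2(Z_{2j}\cup Z_{2j+1})$, which represent the directions not yet observed. Let $F_0$ be the whole space. Suppose that $F_j$ has been constructed from $P_0,\ldots,P_{j-1}$, and let $\Pi$ be the orthogonal projection on it. Decompose $F_j=F_j'\oplus F_j''$ into the spectral subspaces of $\Pi P_j\Pi|_{F_j}$ associated with $[0,p/2)$ and $[p/2,1]$, and put $F_{j+1}=T_jF_j'$.

Given $P_0,\ldots,P_{j-1}$, the trace of $\Pi P_j\Pi$ has expectation $p\dim F_j$. This trace is at most $\dim F_j''+\frac p2\dim F_j$. Therefore
\[
\E[\dim F_{j+1}\,|\,P_0,\ldots,P_{j-1}]\leq\E[\dim F_j'\,|\,P_0,\ldots,P_{j-1}]\leq(1-p/2)\dim F_j .
\]
By Markov's inequality, the event $\mathcal G_x=\{F_J=\{0\}\}$ satisfies (\ref{probG}).

Next, let $\alpha_j={\rm dist}(v_j,F_j)$, and write $\Pi v_j=w'+w''$ with $w'\in F_j'$ and $w''\in F_j''$. Then
\[
\sqrt{p/2}\,\|w''\|\leq\|P_j\Pi v_j\|\leq\|P_jv_j\|+\alpha_j,\qquad\|v_j-w'\|\leq\alpha_j+\|w''\| .
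\]
Since $T_jw'\in F_{j+1}$, relation (\ref{transfer}) yields $\alpha_{j+1}\leq C_R(\alpha_j+[\psi]_{x,R})$. As $\alpha_0=0$, we get $\alpha_J\leq C_R[\psi]_{x,R}$. On $\mathcal G_x$ we have $|\psi(x)|\leq\|v_J\|=\alpha_J$, which is (\ref{local}).

\medskip
{\bf Step 3: Clusters}. Partition $\Lambda$ into the blocks $\Lambda\cap(Rk+\{0,\ldots,R-1\}^d)$, $k\in\Z^d$. Two blocks are adjacent if their indices are at distance one. A block is {\it bad} if $\mathcal G_x$ fails for one of its sites. By (\ref{probG}), this has probability at most
\[
\beta=2R^d(2R+1)^{d-1}(1-p/2)^J .
\]
The states of blocks whose indices are congruent modulo $3$ are independent, because they depend on disjoint parts of $S$. Hence, if $\beta\leq1$, any $t$ given blocks are all bad with probability at most $\beta^{t/3^d}$. Moreover, at most $9^{dt}$ connected families of $t$ blocks contain a given block, as one sees by walking around a spanning tree.

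We now fix $J$, depending only on $d$ and $p$, so large that $9^d\beta^{1/3^d}\leq e^{-1}$. Let $\Omega_x$ be the union of the connected family of bad blocks containing $x$, and let $t_x$ be the number of these blocks. If the block of $x$ is not bad, $\Omega_x=\emptyset$ and $t_x=0$. We have shown that
\begin{equation}\label{tail}
\PP(t_x\geq t)\leq e^{-t},\qquad t\geq0 .
\end{equation}
In particular, with $c=1/(2R)$, the event $\mathcal A=\{t_x<L/R\mbox{ for all }x\in\Lambda\}$ satisfies
\begin{equation}\label{probA}
\PP(\mathcal A^c)\leq L^de^{-L/R}\leq Ce^{-cL}.
\end{equation}

{\bf Step 4: Control at every site}. Put $r_x=R(t_x+2)$. We show that on $\mathcal A$, for all $\delta>0$, $x\in\Lambda$ and $\psi:\Lambda\to\C$,
\begin{equation}\label{key}
|\psi(x)|\leq C_\delta\,e^{\delta t_x}\max_{y\in\Lambda,\ |y-x|\leq r_x}\big(|(H_\Lambda-z)\psi(y)|+\1_S(y)|\psi(y)|\big).
\end{equation}
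By (\ref{residual}), it is enough to prove that $|\psi(x)|\leq C_\delta e^{\delta t_x}[\psi]_{x,r_x}$. If $t_x=0$, this follows from (\ref{local}).

Otherwise, let $\varphi=\psi\1_{\Omega_x}$. The function $D\varphi$ vanishes at distance more than one from $\Omega_x$. At the remaining sites, $D\varphi=D\psi-D(\psi-\varphi)$, and the last term involves only values of $\psi$ at sites of $\Lambda\setminus\Omega_x$ within distance two of $\Omega_x$. The blocks of these sites are adjacent to the cluster and do not belong to it, so they are not bad and (\ref{local}) applies there. Since $\Omega_x$ has diameter at most $Rt_x-1$, we conclude that
\begin{equation}\label{Dphi}
\|D\varphi\|_\infty\leq C[\psi]_{x,r_x}.
\end{equation}

To apply Proposition \ref{subexp}, we remove the boundary of $\Lambda$ by reflection. On $\mathcal A$, the diameter of $\Omega_x$ is at most $L-2$, so $\Omega_x$ does not meet two opposite faces of $\Lambda$. After reflecting some coordinates, we may assume that $\Omega_x\subset\{1,\ldots,L-1\}^d$. For $y\in\Z^d$, define
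\[
\widetilde\varphi(y)={\rm sgn}(y_1)\cdots{\rm sgn}(y_d)\,\varphi(|y_1|,\ldots,|y_d|),\qquad\widetilde q(y)=q(|y_1|,\ldots,|y_d|).
\]
The function $(\Delta+\widetilde q)\widetilde\varphi$ is odd in each coordinate. In the open positive orthant, it equals $D\varphi$ on $\Lambda$ and vanishes elsewhere. Its sup norm is thus $\|D\varphi\|_\infty$. The support of $\widetilde\varphi$ has at most $(2R)^dt_x$ points. Proposition \ref{subexp}, used with $\delta/(2R)^d$ in place of $\delta$, gives
\[
|\psi(x)|\leq\|\widetilde\varphi\|_\infty\leq C_\delta\,e^{\delta t_x}\|D\varphi\|_\infty .
\]
Together with (\ref{Dphi}), this proves (\ref{key}).

\medskip
{\bf Step 5: Averaging over the regular variables}. We turn to part (a). Let $\eta=|I|$ and $\cN=\cN_\Lambda(I)$. We may assume that $I$ is closed and meets $[-M-2d,M+2d]$, which contains the spectrum. Covering $[-M,M]$ by intervals of length $t$ shows that
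\begin{equation}\label{Qlower}
Q(t)\geq\frac t{2M+1},\qquad0<t\leq1 .
\end{equation}
If $\eta>1$ or $L<2R$, then (\ref{eq-main}) follows from $\cN\leq|\Lambda|$. So we assume $\eta\leq1$ and $L\geq2R$, and we take for $z$ the centre of $I$. With $\delta=1/(4n)$, define
\[
w_y=\sum_{x\in\Lambda:\ |x-y|\leq r_x}e^{2\delta t_x},\qquad X=\sum_{y\in\Lambda}w_y .
\]
These variables, like $\mathcal A$, depend only on $S$ and $W$. For the rest of this step we fix $S$ and $W$ such that $\mathcal A$ occurs, and we write $\E_U$ for the expectation over $U$.

Squaring (\ref{key}) and summing over $x$, we get
\[
\|\psi\|^2\leq C_n\sum_{y\in\Lambda}w_y\big(|(H_\Lambda-z)\psi(y)|^2+\1_S(y)|\psi(y)|^2\big).
\]
Sum this over an orthonormal family of $\cN$ eigenvectors of $H_\Lambda$ with eigenvalues in $I$. With $\pi_y=\langle\delta_y,\1_I(H_\Lambda)\delta_y\rangle\leq1$, the result is
\begin{equation}\label{count}
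\cN\leq C_n\sum_{y\in\Lambda}w_y\big(\eta^2+\1_S(y)\,\pi_y\big).
\end{equation}

For $y\in S$, let $\cN_y$ be the number of eigenvalues in $I$ after $U_y$ has been replaced by an independent copy, over which $\E_U$ also averages. Then $\cN_y$ has the same law as $\cN$ and does not depend on $U_y$. By interlacing for rank one perturbations, $\cN_y\geq\cN-1$. Let $k\geq1$ and $Y=\max(\cN-1,0)^{\underline{k-1}}$. Then $\cN^{\underline k}=\cN Y$, and $Y$ is bounded by both $\cN^{\underline{k-1}}$ and $\cN_y^{\underline{k-1}}$. Integrating first in $U_y$ with Lemma \ref{averaging}, we find
\[
\E_U[\pi_yY]\leq\E_U\big[\pi_y\,\cN_y^{\underline{k-1}}\big]\leq11\,Q(\eta)\,\E_U\big[\cN^{\underline{k-1}}\big].
\]
Multiply (\ref{count}) by $Y$ and take expectations. Since $\eta^2\leq CQ(\eta)$ by (\ref{Qlower}), we obtain
\[
\E_U\big[\cN^{\underline k}\big]\leq C_n\,Q(\eta)\,X\ \E_U\big[\cN^{\underline{k-1}}\big].
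\]
Iterating from $k=1$ to $k=n$ gives
\begin{equation}\label{conditional}
\E_U\big[\cN^{\underline n}\big]\leq C_n\,Q(\eta)^nX^n\qquad\mbox{on }\mathcal A .
\end{equation}

{\bf Step 6: End of the proof of (a)}. We have $X\leq\sum_{x\in\Lambda}(2r_x+1)^de^{2\delta t_x}$ and $2\delta n=\frac12$. By Minkowski's inequality and (\ref{tail}),
\[
\E[X^n]\leq|\Lambda|^n\max_{x\in\Lambda}\E\big[(2r_x+1)^{dn}e^{t_x/2}\big]\leq C_n|\Lambda|^n .
\]
On $\mathcal A^c$ we use $\cN\leq|\Lambda|$. Then (\ref{conditional}) and (\ref{probA}) yield
\[
\E\big[\cN^{\underline n}\big]\leq C_n\,Q(\eta)^n|\Lambda|^n+C|\Lambda|^ne^{-cL},
\]
which is (\ref{eq-main}).

\medskip
{\bf Step 7: Proof of (b)}. The measures $\lambda_x$ now have densities bounded by $\rho$. We use the following form of the Aizenman--Molchanov bound (\cite{AM}; see also \cite[Lemma 2.1]{ASFH}). Let $A$ be a self-adjoint matrix, $u,v$ two sites, and $U_u,U_v$ independent variables with densities bounded by $\rho$. Then, for $s\in(0,1)$ and $z\notin\R$,
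\begin{equation}\label{AMbound}
\E\,\Big|\Big\langle\delta_u,\Big(A+\sum_{w\in\{u,v\}}U_w\Pi_w-z\Big)^{-1}\delta_v\Big\rangle\Big|^s\leq C_{s,\rho},
\end{equation}
uniformly in $A$ and $z$. The case $u=v$ is included.

If $|z|>M+2d+1$, then $\|(H-z)^{-1}\|\leq1$ and there is nothing to prove. Otherwise, let $L\geq 2R$ and let $G(x,y)$ be the kernel of $(H_\Lambda-z)^{-1}$. It is symmetric, and $(H_\Lambda-z)G(\cdot,y)=\delta_y$. Write $S_x=\{u\in S:|u-x|\leq r_x\}$. On $\mathcal A$, two applications of (\ref{key}) with $\delta=\frac14$ give
\[
|G(x,y)|\leq Ce^{t_x/4}\Big(1+\max_{u\in S_x}|G(y,u)|\Big)\leq Ce^{(t_x+t_y)/4}\Big(1+\max_{u\in S_x,\ v\in S_y}|G(u,v)|\Big),
\]
where a maximum over the empty set is zero. For $u,v\in S$, inequality (\ref{AMbound}) shows that $\E_U|G(u,v)|^s\leq C_{s,\rho}$. Bounding the maximum by a sum, and using the Cauchy--Schwarz inequality with (\ref{tail}), we get
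\[
\E\big[|G(x,y)|^s\1_{\mathcal A}\big]\leq C_{s,\rho}\,\E\big[e^{(t_x+t_y)/4}(2r_x+1)^d(2r_y+1)^d\big]\leq C_{s,\rho}.
\]
By (\ref{probA}), the contribution of $\mathcal A^c$ is at most $C|{\rm Im}\,z|^{-s}e^{-cL}$.

These bounds hold for every translate of $\Lambda$. Keep $x,y,z$ fixed and let the cubes increase to $\Z^d$. By strong resolvent convergence, $G(x,y)$ tends to $\langle\delta_x,(H-z)^{-1}\delta_y\rangle$, and Fatou's lemma gives (b).\fin

\begin{thebibliography}{99}
\small

\bibitem{AM} M. Aizenman and S. Molchanov (1993). Localization at large disorder and at extreme energies: an elementary derivation. {\it Comm. Math. Phys.} {\bf 157}, 245--278.

\bibitem{ASFH} M. Aizenman, J. Schenker, R. Friedrich and D. Hundertmark (2001). Finite-volume fractional-moment criteria for Anderson localization. {\it Comm. Math. Phys.} {\bf 224}, 219--253.

\bibitem{BHS} J. Bellissard, P. Hislop and G. Stolz (2007). Correlation estimates in the Anderson model. {\it J. Stat. Phys.} {\bf 129}, 649--662.

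\bibitem{BK} J. Bourgain and C. Kenig (2005). On localization in the continuous Anderson--Bernoulli model in higher dimension. {\it Invent. Math.} {\bf 161}, 389--426.

\bibitem{BLMS} L. Buhovsky, A. Logunov, E. Malinnikova and M. Sodin (2022). A discrete harmonic function bounded on a large portion of $\Z^2$ is constant. {\it Duke Math. J.} {\bf 171}, 1349--1378.

\bibitem{CKM} R. Carmona, A. Klein and F. Martinelli (1987). Anderson localization for Bernoulli and other singular potentials. {\it Comm. Math. Phys.} {\bf 108}, 41--66.

\bibitem{CGK} J.-M. Combes, F. Germinet and A. Klein (2009). Generalized eigenvalue-counting estimates for the Anderson model. {\it J. Stat. Phys.} {\bf 135}, 201--216.

\bibitem{CHK} J.-M. Combes, P. Hislop and F. Klopp (2007). An optimal Wegner estimate and its application to the global continuity of the integrated density of states for random Schr\"odinger operators. {\it Duke Math. J.} {\bf 140}, 469--498.

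\bibitem{CS} W. Craig and B. Simon (1983). Log H\"older continuity of the integrated density of states for stochastic Jacobi matrices. {\it Comm. Math. Phys.} {\bf 90}, 207--218.

\bibitem{DS} J. Ding and C. Smart (2020). Localization near the edge for the Anderson Bernoulli model on the two dimensional lattice. {\it Invent. Math.} {\bf 219}, 467--506.

\bibitem{EK} A. Elgart and A. Klein (2014). Ground state energy of trimmed discrete Schr\"odinger operators and localization for trimmed Anderson models. {\it J. Spectr. Theory} {\bf 4}, 391--413.

\bibitem{GV} G. M. Graf and A. Vaghi (2007). A remark on the estimate of a determinant by Minami. {\it Lett. Math. Phys.} {\bf 79}, 17--22.

\bibitem{Imbrie} J. Imbrie. Localization and eigenvalue statistics for the lattice Anderson model with discrete disorder. arXiv:1705.01916.

\bibitem{Kirsch} W. Kirsch. An invitation to random Schr\"odinger operators. arXiv:0709.3707.

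\bibitem{Krymskii} S. Krymskii. On the lowest possible dimension of supports of solutions to the discrete Schr\"odinger equation. arXiv:2401.02800.

\bibitem{LePage} \'E. Le Page (1984). R\'epartition d'\'etat d'un op\'erateur de Schr\"odinger al\'eatoire. In {\it Probability Measures on Groups VII}, Lecture Notes in Math. {\bf 1064}, 309--367.

\bibitem{LLZ} L. Li, S. Liu and L. Zhang. Localization near the edge for the lattice Anderson--Bernoulli model on general dimension. arXiv:2609.30209.

\bibitem{LZ} L. Li and L. Zhang (2022). Anderson--Bernoulli localization on the three-dimensional lattice and discrete unique continuation principle. {\it Duke Math. J.} {\bf 171}, 327--415.

\bibitem{Minami} N. Minami (1996). Local fluctuation of the spectrum of a multidimensional Anderson tight binding model. {\it Comm. Math. Phys.} {\bf 177}, 709--725.

\bibitem{NP} I. Nourdin and G. Poly (2015). An invariance principle under the total variation distance. {\it Stochastic Process. Appl.} {\bf 125}, 2190--2205.

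\bibitem{Prohorov} Yu. V. Prohorov (1952). A local theorem for densities. {\it Doklady Akad. Nauk SSSR} {\bf 83}, 797--800.

\bibitem{RM} C. Rojas-Molina (2014). The Anderson model with missing sites. {\it Oper. Matrices} {\bf 8}, 287--299.

\bibitem{ST} B. Simon and M. Taylor (1985). Harmonic analysis on ${\rm SL}(2,\R)$ and smoothness of the density of states in the one-dimensional Anderson model. {\it Comm. Math. Phys.} {\bf 101}, 1--19.

\bibitem{Wang} Y. Wang. Sparse supports of lattice eigenfunctions: quantitative growth and algebraic rigidity. arXiv:2608.01673.

\bibitem{Wegner} F. Wegner (1981). Bounds on the density of states in disordered systems. {\it Z. Phys. B} {\bf 44}, 9--15.

\end{thebibliography}

\end{document}
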